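\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\e}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Two weight inequalities on the line]{Two weight inequalities for singular integrals on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Under a Muckenhoupt condition, we characterize by testing the two weight $L^p\to L^q$ inequality for every Calder\'on--Zygmund operator on the line with Lipschitz kernel. The measures and the exponents are arbitrary, and no energy condition is assumed. For the Hilbert transform this proves two conjectures of Hyt\"onen and Vuorinen. The result fails for every weaker modulus of continuity, and for Lipschitz kernels in every higher dimension.
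\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

Let $\sigma$ and $\omega$ be locally finite positive Borel measures on $\R$, and let $1<p,q<\infty$. The two weight problem asks when the operator
$$
Tf(x)=\int k(x,y)f(y)\,d\sigma(y)
$$
is bounded from $L^p(\sigma)$ to $L^q(\omega)$. Following Sawyer, one hopes that it is enough to test $T$ and its adjoint $T^*g(y)=\int k(x,y)g(x)\,d\omega(x)$ on indicators of intervals.

Nazarov, Treil and Volberg \cite{NTV1} proved this for $p=q=2$ and the family of Haar multipliers, which they proposed as a model for singular integrals. The model is now well understood. Individual multipliers were treated in \cite{NTV2}. For $p\ne2$ an example of Nazarov shows that single indicators are not enough, and Vuorinen \cite{V} proved that one should test on sequences of indicators instead.

Much less is known for actual singular integrals. For the Hilbert transform and $p=q=2$ the problem was solved by Lacey, Sawyer, Shen and Uriarte-Tuero \cite{LSSU} and Lacey \cite{L}, and for measures with common atoms by Hyt\"onen \cite{H}. These proofs use the monotonicity of the kernel to derive the so-called energy conditions. For a general kernel the energy conditions have been imposed as an extra hypothesis \cite{SSU1}, although they are not necessary even on the line \cite{SSU2}. See \cite{LSSW} for a recent account.

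For the Hilbert transform and $p=q\neq2$, Hyt\"onen and Vuorinen \cite{HV} conjectured two characterizations by quadratic conditions. For general measures, the best result we know is due to Sawyer and Wick \cite{SW}. It requires $4/3<p<4$, no common atoms, and an additional ``extended energy'' hypothesis. We remove all three restrictions, and we do not use monotonicity.

Let us fix the notation. Let $\cD$ be a dyadic lattice whose endpoints are not atoms of $\sigma$ or $\omega$; almost every translate of the standard lattice will do. We consider bounded real Borel kernels such that
\begin{gather}
|k(x,y)|\le |x-y|^{-1},\label{size}\\
|k(x,y)-k(x',y)|+|k(y,x)-k(y,x')|\le \frac{|J|}{\dist(y,J)^2}\label{lip}
\end{gather}
whenever $J\in\cD$, $x,x'\in J$ and $\dist(y,J)\ge|J|$. No estimate will depend on $\sup|k|$. Up to a constant factor, this class contains the smooth truncations of all Calder\'on--Zygmund kernels of H\"older exponent $1$. It also contains the finite Haar multipliers, for which the left side of \eqref{lip} is zero.

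Write $\|\{f_i\}\|_{p,\sigma}=\|(\sum_i f_i^2)^{1/2}\|_{L^p(\sigma)}$, and let $c_I$ be the center of $I$. Let $\fT$ and $\cA$ be the best constants in the \emph{quadratic testing} and \emph{quadratic Muckenhoupt} conditions
\begin{gather}
\|\{a_i\chi_{I_i}T\chi_{I_i}\}\|_{q,\omega}\le \fT\,\|\{a_i\chi_{I_i}\}\|_{p,\sigma},\qquad I_i\in\cD,\ a_i\in\R,\label{test}\\
\Bigl\|\Bigl\{\chi_{I_i}\int_{\R\setminus I_i}\frac{f_i(y)}{|y-c_{I_i}|}\,d\sigma(y)\Bigr\}\Bigr\|_{q,\omega}\le\cA\,\|\{f_i\}\|_{p,\sigma}.\label{muck}
\end{gather}
In \eqref{muck} the $I_i$ are arbitrary bounded intervals. A star means that $(T,\sigma,\omega,p,q)$ is replaced by $(T^*,\omega,\sigma,q',p')$. If $p\le2\le q$, then by Minkowski's inequality it suffices to check \eqref{test} and \eqref{muck} on single intervals. For $p=q=2$ they are therefore Sawyer's condition and the Poisson $A_2$ condition with holes of \cite{H}.

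Here are our three main results.

\begin{thm}\label{t1}
Let $1<p,q<\infty$, and let $k$ satisfy \eqref{size} and \eqref{lip}. Then
$$
\fT+\fT^*\lesssim\|T\|_{L^p(\sigma)\to L^q(\omega)}\lesssim \fT+\fT^*+\cA+\cA^*,
$$
with constants depending only on $p$ and $q$.
\end{thm}

For an elliptic kernel the Muckenhoupt conditions are necessary too. Let $\fG$ be the \emph{global} testing constant. It is defined as in \eqref{test}, but with arbitrary bounded intervals and with $T\chi_{I_i}$ in place of $\chi_{I_i}T\chi_{I_i}$.

\begin{thm}\label{t2}
Let $1<p,q<\infty$. Let $k(x,y)=1/(y-x)$ or, more generally, let $k$ be real and $C^1$ off the diagonal, with $\delta\le|x-y|\,|k|\le1$ and $|\nabla k|\le C|x-y|^{-2}$ for some $\delta,C>0$. Let $T_\e$ have the kernel $k\chi_{\{|x-y|>\e\}}$, and take the supremum over $\e>0$ in all testing constants. Then
$$
\sup_{\e>0}\|T_\e\|_{L^p(\sigma)\to L^q(\omega)}\asymp\fG+\fG^*\asymp\fT+\fT^*+\cA+\cA^*,
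$$
with constants depending only on $p,q,\delta,C$.
\end{thm}

For the Hilbert transform and $p=q$ these are the two conjectures of Hyt\"onen and Vuorinen, as they are formulated in \cite{SW}. The second conjecture also included a weak boundedness assumption, which turns out to be superfluous. As far as we know, Theorem \ref{t1} is new even for $p=q=2$.

One would expect H\"older continuity of the kernel to be enough, and the dimension to be irrelevant. Both expectations are wrong. For a measure $\mu$ on $\R^n$ and $z=(s,t)\in\R^{n+1}_+$ put $\cP\mu(z)=\int t^n|z-y|^{-2n}\,d\mu(y)$.

\begin{thm}\label{t3}
Let $n\ge1$. Let $\Omega$ be increasing and concave on $[0,1]$, with $\Omega(t)\to0$ and $\Omega(t)/t^n\to\infty$ as $t\to0$. Then there are finite measures $\sigma,\omega$ on a line in $\R^n$ and continuous compactly supported kernels $k$ for which $\|T\|_{L^2(\sigma)\to L^2(\omega)}$ is arbitrarily large, although
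\begin{enumerate}
\item $k$ defines a contraction on unweighted $L^2(\R^n)$, $|k(x,y)|\le|x-y|^{-n}$, and for $|x-x'|\le|x-y|/2$
$$
|k(x,y)-k(x',y)|+|k(y,x)-k(y,x')|\le\Omega\Bigl(\frac{|x-x'|}{|x-y|}\Bigr)|x-y|^{-n};
$$
\item $\cP\sigma\cdot\cP\omega\le1$ on $\R^{n+1}_+$;
\item $\|T\chi_Q\|^2_{L^2(\omega)}\le4\sigma(Q)$ and $\|T^*\chi_Q\|^2_{L^2(\sigma)}\le4\omega(Q)$ for all cubes $Q$.
\end{enumerate}
\end{thm}

For $n=1$ and $p=q=2$, condition (2) gives $\cA+\cA^*\lesssim1$. So on the line the testing theorem holds for the modulus $\Omega$ if and only if $\Omega(t)=O(t)$. For $n\ge2$ it fails already for $\Omega(t)=t$.

A few words about the method. We split the martingale expansion into blocks, stopping whenever a Poisson-type integral of $\sigma$ doubles. Inside a block, whatever is not a paraproduct is controlled by the Muckenhoupt condition alone. The Lipschitz condition is exactly what makes distant blocks almost orthogonal. Neither energy nor random lattices appear.

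Several tools are borrowed. Paraproducts handled by testing go back to \cite{NTV1,NTV2}, and their quadratic form to \cite{V}. Hardy inequalities for adjacent intervals were used in \cite{H}. The auxiliary weight for $p<2$ is in the spirit of Maurey and Rubio de Francia. Removing one heavy atom is the idea behind the punctured $A_2$ conditions (see \cite{LSSW}). Our counterexample iterates a Cantor construction like the one in \cite{LSU}.

\section{Necessary conditions}

By Khintchine's inequality, a bounded operator from $L^p(\sigma)$ to $L^q(\omega)$ acts on $\ell^2$-valued functions with comparable norm. Applying it to $\{a_i\chi_{I_i}\}$, we get $\fT\le\fG\lesssim\|T\|$, and likewise for the dual constants.

Write $\av f_I$ for the $\sigma$-average of $f$ over $I$, and $\cM$ for the uncentered maximal operator with respect to $\sigma$. On the line $\cM$ is bounded on $L^t(\sigma)$ for $1<t\le\infty$, uniformly in $\sigma$. It follows that for arbitrary intervals
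\begin{equation}\label{stein}
\|\{\av{f_i}_{I_i}\chi_{I_i}\}\|_{p,\sigma}\lesssim\|\{f_i\}\|_{p,\sigma}.
\end{equation}
Indeed, for $p\ge2$ use $\int_{I}\av{f}_{I}^2\varphi\,d\sigma\le\int f^2\cM\varphi\,d\sigma$ with $0\le\varphi\in L^{(p/2)'}(\sigma)$. The case $p<2$ follows by duality.

Now let $k$ be as in Theorem \ref{t2}. If $x\notin I$, then $k(x,\cdot)$ has constant sign on $I$. Hence, as $\e\to0$, $|T_\e\chi_I(x)|$ increases to a limit which is at least $\delta\sigma(I)/(2|x-c_I|)$. Global testing with $a_i=\av{f_i}_{I_i}$ and \eqref{stein} give
$$
\Bigl\|\Bigl\{\frac{\chi_{\R\setminus I_i}(x)}{|x-c_{I_i}|}\int_{I_i}f_i\,d\sigma\Bigr\}\Bigr\|_{q,\omega}\lesssim\fG\,\|\{f_i\}\|_{p,\sigma}.
$$
This is the adjoint of the inequality that defines $\cA^*$. So $\cA^*\lesssim\fG$, and symmetrically $\cA\lesssim\fG^*$.

\section{Hardy inequalities and the reduction of Theorem \ref{t2} to Theorem \ref{t1}}

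Put $\cA_0=\cA+\cA^*$. We will use the Muckenhoupt conditions only through the operators
$$
P_af(x)=\int_{y\ne x}\frac{f(y)}{|x-a|+|y-a|}\,d\sigma(y),\qquad a\in\R.
$$

\begin{lem}\label{hardy}
For any points $a_i$ we have $\|\{P_{a_i}f_i\}\|_{q,\omega}\lesssim\cA_0\|\{f_i\}\|_{p,\sigma}$.
\end{lem}

\begin{proof}
Let $u_a(x,y)=|y-a|^{-1}$ if $|y-a|>|x-a|$, and $u_a(x,y)=0$ otherwise. The kernel of $P_a$ is at most the lower limit of $u_b(x,y)+u_b(y,x)$ as $b\to a$, $b\neq a$. By Fatou's lemma and duality, it suffices to prove the estimate for the kernels $u_{a_i}$, with the constant $\cA$.

Fix $a$. By monotone convergence we may take $f\ge0$ bounded, compactly supported, and zero near $a$. The function
$$
U(t)=\int_{|y-a|>t}\frac{f(y)}{|y-a|}\,d\sigma(y),\qquad t\ge0,
$$
is bounded, nonincreasing and right continuous. So $\{U>2^m\}=[0,t_m)$ for $m\in\mathbb Z$. For those $m$ with $t_{m+1}<t_m$ put
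$$
I_m=(a-t_m,a+t_m),\qquad f_m=f\chi_{\{t_m\le|y-a|\le t_{m-1}\}}.
$$
Each point lies in at most two of these annuli, so $\sum f_m^2\le2f^2$. Also
$$
\int \frac{f_m(y)}{|y-a|}\,d\sigma(y)=U(t_m-)-U(t_{m-1})\ge2^{m-1}.
$$
If $2^m<U(|x-a|)\le2^{m+1}$, then $t_{m+1}\le|x-a|<t_m$. Therefore
$$
\int u_a(x,y)f(y)\,d\sigma(y)=U(|x-a|)\le4\sup_m\chi_{I_m}(x)\int_{\R\setminus I_m}\frac{f_m(y)}{|y-a|}\,d\sigma(y).
$$
Do this for every pair $(a_i,f_i)$ and apply \eqref{muck}.
\end{proof}

Let us deduce Theorem \ref{t2}. Take a smooth $\varphi$ with $0\le\varphi\le1$, $\varphi=0$ on $[0,1]$ and $\varphi=1$ on $[2,\infty)$. Theorem \ref{t1} applies to a fixed multiple of $\varphi(|x-y|/\e)k(x,y)$. This kernel differs from that of $T_\e$ by at most $\e^{-1}\chi_{\{0<|x-y|\le2\e\}}$. Cut $\R$ into intervals $Q$ of length $\e$. On $Q$ the difference of the two operators is dominated by a multiple of $P_{c_Q}(|f|\chi_{5Q})$. By Lemma \ref{hardy} its norm, and hence its testing constants, are $\lesssim\cA_0$. Together with Section 1 this gives
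$$
\sup_\e\|T_\e\|\lesssim\fT+\fT^*+\cA_0\lesssim\fG+\fG^*\lesssim\sup_\e\|T_\e\|.
$$

\section{Reduction of Theorem \ref{t1} to the estimate of one sum}

We write $\av{Tf,g}=\int Tf\cdot g\,d\omega$, $\|f\|_p=\|f\|_{L^p(\sigma)}$ and $\|g\|_t=\|g\|_{L^t(\omega)}$.

Any bounded set is covered by two adjacent intervals of $\cD$. If $x$ and $y$ lie on different sides of their common endpoint $a$, then $|k(x,y)|$ is at most the kernel of $P_a$. So we may restrict both measures to one interval $I_0\in\cD$.

\subsection{Whitney martingales}
The \emph{children} of a dyadic interval $I$ will be the maximal dyadic $K\subset I$ with $\dist(K,\R\setminus I)\ge|K|$. For $I=[0,1)$ they are $[2^{-j},2^{1-j})$ and $[1-2^{1-j},1-2^{-j})$, $j\ge2$. They cover $I$ except for its left endpoint, which carries no mass. Let $\cW$ consist of $I_0$ and all its descendants, and let $\hat K$ be the parent of $K$ in $\cW$. Then
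\begin{equation}\label{whit}
|K|\le|\hat K|/4,\qquad\dist(K,\R\setminus\hat K)=|K|.
\end{equation}
Through Section 5 all intervals belong to $\cW$.

On an interval of measure zero we define averages to be those of the parent. Put
$$
d_{I_0}=\av f_{I_0},\qquad d_I=\av f_I-\av f_{\hat I},\qquad\Delta_If=\sum_{\hat K=I}d_K\chi_K .
$$
Define $e_I$ and $\Delta_Ig$ in the same way from $g$ and $\omega$. Let $Mf=\sup_{I\in\cW}\av{|f|}_I\chi_I$.

We need two classical martingale inequalities. Both hold for any filtration and any exponent in $(1,\infty)$. The first is Burkholder's inequality for $\ell^2$-valued martingales \cite{B}:
\begin{equation}\label{burk}
\Bigl\|\Bigl\{\sum_I\e_{\nu,I}\Delta_If\Bigr\}_\nu\Bigr\|_{p,\sigma}\lesssim\|f\|_p\qquad\text{if }\ \sum_\nu\e_{\nu,I}^2\le1\text{ for all }I.
\end{equation}
In particular, $\|\{\Delta_If\}\|_{p,\sigma}\le\|\{d_I\chi_I\}\|_{p,\sigma}\lesssim\|f\|_p$. The second is the Fefferman--Stein inequality \cite[Section 3.2]{HNVW}:
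\begin{equation}\label{fs}
\|\{Mf_\nu\}\|_{p,\sigma}\lesssim\|\{f_\nu\}\|_{p,\sigma}.
\end{equation}

By density, let $f$ and $g$ be finite linear combinations of indicators of intervals from $\cW$. Then only finitely many $\Delta_If$ and $\Delta_Ig$ are nonzero, and the following series converges absolutely:
$$
\av{Tf,g}=\sum_{I,J}d_Ie_J\av{T\chi_I,\chi_J}=\Sigma_1+\Sigma_2+\Sigma_3+\Sigma_4 .
$$
The four sums correspond to $I=J$, $I\cap J=\emptyset$, $J\subsetneq I$ and $I\subsetneq J$.

\subsection{Estimates of $\Sigma_1$ and $\Sigma_2$}
The first sum is immediate:
$$
|\Sigma_1|\le\|\{d_I\chi_IT\chi_I\}\|_{q,\omega}\|\{e_I\chi_I\}\|_{q',\omega}\lesssim\fT\|f\|_p\|g\|_{q'}.
$$

In $\Sigma_2$ we group the pairs by their smallest common ancestor $Q$. For $m\ge1$ let $f_{Q,m}=\sum\Delta_Rf$, where $R$ runs over the intervals $m-1$ generations below $Q$. Define $g_{Q,n}$ in the same way. Let $X_Q$ be the set of pairs $(x,y)$ lying in different children of $Q$. Then
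$$
\Sigma_2=\sum_{m,n\ge1}\sum_Q\iint_{X_Q}k(x,y)f_{Q,m}(y)g_{Q,n}(x)\,d\sigma(y)\,d\omega(x).
$$
Suppose that $m\ge3$, that $R$ lies in a child $K$ of $Q$, and that $x\notin K$. By \eqref{whit}, $\dist(x,R)\ge4^{m-3}|R|$. Since $\Delta_Rf$ has mean zero, \eqref{lip} gives
$$
\Bigl|\int k(x,y)\Delta_Rf(y)\,d\sigma(y)\Bigr|\lesssim4^{-m}\int\frac{|\Delta_Rf(y)|}{|x-y|}\,d\sigma(y).
$$
The same applies to $g$ if $n\ge3$, and for $m,n\le2$ we use \eqref{size}. Thus
$$
|\Sigma_2|\lesssim\sum_{m,n}4^{-\max(m,n)}\sum_Q\iint_{X_Q}\frac{|f_{Q,m}(y)|\,|g_{Q,n}(x)|}{|x-y|}\,d\sigma(y)\,d\omega(x).
$$

If $x$ and $y$ lie in nonadjacent children of $Q$, then $|x-y|\gtrsim|x-a|+|y-a|$ for one of the two endpoints $a$ of $Q$. If they lie in adjacent children, the same holds with $a$ the common endpoint of these children. In that case we restrict both functions to the union of the two children; each point lies in at most two such unions. By Lemma \ref{hardy}, the sum over $Q$ is therefore
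$$
\lesssim\cA_0\|\{f_{Q,m}\}_Q\|_{p,\sigma}\|\{g_{Q,n}\}_Q\|_{q',\omega}.
$$
Since $\sum_Qf_{Q,m}^2\le\sum_R(\Delta_Rf)^2$, and similarly for $g$, we get $|\Sigma_2|\lesssim\cA_0\|f\|_p\|g\|_{q'}$.

\subsection{The main sum}
Collecting the children of each interval, we have
$$
\Sigma_3=\sum_J\av{Tf^J,\Delta_Jg},\qquad f^J=\sum_{I\supseteq J}d_I\chi_I .
$$
Note that $f^J=\av f_J$ on $J$, and $f^J=\av f_{\hat K}$ on $\hat K\setminus K$ for $K\supseteq J$. The sum $\Sigma_4$ is symmetric to $\Sigma_3$. So Theorem \ref{t1} is reduced to the estimate
\begin{equation}\label{main}
|\Sigma_3|\lesssim(\fT+\cA_0)\|f\|_p\|g\|_{q'},
\end{equation}
which occupies the next two sections.

\section{Paraproducts, an auxiliary weight and an imbedding lemma}

Assume $\|f\|_p\ne0$. Fix a finite set $\cW_0\subset\cW$ which contains $I_0$, is closed under taking parents, and contains every $J$ with $\Delta_Jf\ne0$ or $\Delta_Jg\ne0$. All stopping intervals will be chosen from $\cW_0$, and $J$ will run over $\cW_0$.

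The \emph{principal intervals} of a function $\phi$ in $S$ are defined as usual. We start with $S$, and with each chosen $G$ we choose the maximal $I\subset G$ such that $\av{|\phi|}_I>2\av{|\phi|}_G$. Let $\pi I$ be the smallest principal interval containing $I$. Then, for $s>0$,
\begin{equation}\label{princ}
\av{|\phi|}_K\le2\av{|\phi|}_{\pi I}\quad(I\subseteq K\subseteq S),\qquad\sum_G\av{|\phi|}_G^s\chi_G\lesssim_s(M\phi)^s .
\end{equation}

\begin{lem}\label{para}
Suppose that $|c_{\nu,J}|\le a_\nu$, that $c_{\nu,J}=0$ unless $J\subseteq I_\nu$, and that for each $J$ at most $16$ of the $c_{\nu,J}$ are nonzero. Then
$$
\Bigl|\sum_{\nu,J}c_{\nu,J}\av{T\chi_{I_\nu},\Delta_Jg}\Bigr|\lesssim\fT\,\|\{a_\nu\chi_{I_\nu}\}\|_{p,\sigma}\|g\|_{q'} .
$$
\end{lem}

\begin{proof}
Discard the $\nu$ with $a_\nu=0$, and put $g_\nu=\sum_J(c_{\nu,J}/a_\nu)\Delta_Jg$. The sum equals $\int\sum_\nu a_\nu\chi_{I_\nu}T\chi_{I_\nu}\cdot g_\nu\,d\omega$. Apply H\"older's inequality, \eqref{test} and \eqref{burk}.
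\end{proof}

\subsection{The weight}
Any set $\cS$ with $I_0\in\cS\subset\cW_0$ splits $\cW_0$ into \emph{blocks}. The block $\cB_S$, $S\in\cS$, consists of those $I$ for which $S$ is the smallest member of $\cS$ containing $I$. Put
$$
\phi_S=\sum_{I\in\cB_S}\Delta_If,\qquad h_{\cS}=\Bigl(\av{|f|}_{I_0}^2+f^2+\sum_{S\in\cS}(M\phi_S)^2\Bigr)^{1/2}.
$$
Our choice of $\cS$ will depend on a weight, so we need a weight that serves all $\cS$ at once.

There are finitely many possible $\cS$. Among the functions $(\sum_{\cS}\lambda_{\cS}h_{\cS}^2)^{1/2}$ with $\lambda_{\cS}\ge0$ and $\sum\lambda_{\cS}=1$, let $\Phi$ have the largest norm in $L^p(\sigma)$. It is bounded and bounded away from zero, and $\Phi\ge|f|$. Apply \eqref{fs}, and then \eqref{burk} with $\nu=(\cS,S)$ and $\e_{\nu,I}=\lambda_{\cS}^{1/2}$ for $I\in\cB_S$, zero otherwise. This gives $\|\Phi\|_p\lesssim\|f\|_p$.

Normalize $f$ so that $\|\Phi\|_p=1$. Then $\|f\|_p\asymp1$. Define
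$$
\theta=\max(2-p,0),\qquad\rho=(M\Phi)^\theta,\qquad
[u]=\begin{cases}\|u\|_{L^p(\sigma)},&p\ge2,\\ \|u\|_{L^2(\rho^{-1}\sigma)},&p<2.\end{cases}
$$
Thus $0\le\theta<1$, and $\rho=1$ when $p\ge2$. We claim that
\begin{equation}\label{wt}
\|u\|_p\lesssim[u],\qquad[M\Phi]\lesssim1,\qquad[h_{\cS}]\le1\ \text{ for every }\cS .
\end{equation}
For $p\ge2$ this is clear. For $p<2$ the first two inequalities follow from H\"older's inequality and $\int(M\Phi)^pd\sigma\lesssim1$. For the third, the function $t\mapsto\int((1-t)\Phi^2+th_{\cS}^2)^{p/2}d\sigma$ attains its maximum over $[0,1]$ at $t=0$. Differentiating, we get $\int h_{\cS}^2\Phi^{p-2}d\sigma\le1$, and $\rho^{-1}\le\Phi^{p-2}$ almost everywhere.

\subsection{The imbedding lemma}
Put
$$
\kappa_I(y)=\frac1{|I|+|y-c_I|},\qquad W_I=\int\kappa_I^2\rho\,d\sigma .
$$
The next lemma will absorb all terms that are not paraproducts.

\begin{lem}\label{imb}
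Let $u_\nu$ be supported on $I_\nu$. Let $b_{\nu,J}\ge0$ vanish unless $J\subseteq I_\nu$, and suppose that for all $\nu$ and $x$
$$
\sum_{J\ni x}b_{\nu,J}^2\lesssim W_{I_\nu}\int u_\nu^2\rho^{-1}\,d\sigma .
$$
Then
$$
\sum_J\Bigl(\sum_\nu b_{\nu,J}^2\Bigr)^{1/2}\|\Delta_Jg\|_1\lesssim\cA_0\Bigl[\Bigl(\sum_\nu u_\nu^2\Bigr)^{1/2}\Bigr]\,\|g\|_{q'} .
$$
\end{lem}

\begin{proof}
Put $\gamma_\nu=\int u_\nu^2\rho^{-1}d\sigma$ and $u=(\sum u_\nu^2)^{1/2}$. If one point of an interval $I$ carries more than half of $\int_I\rho\,d\sigma$, let $I^\circ$ be $I$ without this point. Otherwise let $I^\circ=I$. Since $\Delta_Jg$ has mean zero, deleting one point loses at most half of its $L^1(\omega)$ norm.

Write $(\sum_\nu b_{\nu,J}^2)^{1/2}=\sum_\nu\e_{\nu,J}b_{\nu,J}$ with $\e_{\nu,J}\ge0$ and $\sum_\nu\e_{\nu,J}^2\le1$. The sum to be estimated is at most
$$
2\int\sum_{\nu,J}b_{\nu,J}\chi_{I_\nu^\circ}\,\e_{\nu,J}|\Delta_Jg|\,d\omega\lesssim\|\{(\gamma_\nu W_{I_\nu})^{1/2}\chi_{I^\circ_\nu}\}\|_{q,\omega}\,\|g\|_{q'} .
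$$

Let $f_\nu=(\gamma_\nu/W_I)^{1/2}\kappa_I\rho$, where $I=I_\nu$. Since $\kappa_I\asymp|I|^{-1}$ on $I$, for $x\in I^\circ$ we have
$$
P_{c_I}f_\nu(x)\ge(\gamma_\nu/W_I)^{1/2}\int_{y\ne x}\kappa_I^2\rho\,d\sigma\gtrsim(\gamma_\nu W_I)^{1/2}.
$$
By Lemma \ref{hardy} it remains to prove that $\|\{f_\nu\}\|_{p,\sigma}\lesssim[u]$.

If $p<2$, this follows from \eqref{wt}, because $\int f_\nu^2\rho^{-1}d\sigma=\gamma_\nu$. If $p\ge2$, note that $\kappa_I$ is comparable to a function whose superlevel sets are intervals containing $I$. Hence for $\varphi\ge0$
$$
\int f_\nu^2\varphi\,d\sigma\lesssim\gamma_\nu\inf_I\cM\varphi\le\int u_\nu^2\,\cM\varphi\,d\sigma .
$$
Sum over $\nu$ and take the supremum over the unit ball of $L^{(p/2)'}(\sigma)$.
\end{proof}

\section{The estimate of the main sum}

We will use \eqref{lip} in the following form. If $J\subseteq L$ and $r$ vanishes on $\hat L$, then
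\begin{equation}\label{err}
|\av{Tr,\Delta_Jg}|\lesssim|J|\int\kappa_L^2|r|\,d\sigma\cdot\|\Delta_Jg\|_1 .
\end{equation}
Indeed, $\Delta_Jg$ has mean zero. For $y\notin\hat L$ we have $\dist(y,J)\ge\dist(y,L)\ge|L|$, and so $\kappa_L(y)^{-1}\le\frac52\dist(y,J)$.

Now we choose $\cS$. It contains $I_0$, and with each $S$ it contains the maximal $I\subset S$ such that $W_I>2W_S$. We call these the \emph{successors} of $S$. Thus $W_I\le2W_S$ for $I\in\cB_S$.

Given $J$, let $I_0=S_0\supsetneq S_1\supsetneq\dots\supsetneq S_n$ be the members of $\cS$ containing $J$. We call $n$ the \emph{level} of $J$. If $n\ge7$, put $Q=S_{n-7}$. For $S=S_i$ let $L$ be the smallest interval of $\cB_S$ containing $J$, and put
$$
\psi_{S,J}=\sum_{L\subsetneq I\subsetneq S}d_I\chi_I .
$$
Then
\begin{equation}\label{dec}
f^J=f^Q+\sum_{i=\max(n-7,0)}^n\psi_{S_i,J}+\bigl(\text{at most 16 terms }d_I\chi_I,\ I\supseteq J\bigr),
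\end{equation}
where $f^Q$ is omitted if $n<7$. The single terms are the first and last intervals of the blocks involved. By Lemma \ref{para} they contribute $O(\fT\|g\|_{q'})$ to $\Sigma_3$.

\subsection{Near blocks}
We may assume $L\neq S$, since otherwise $\psi_{S,J}=0$. On $\hat L$ the function $\psi_{S,J}$ equals $\av{\phi_S}_{\hat L}$. At any other point of $S$ it is an average of $\phi_S$ over an interval containing that point. So $|\psi_{S,J}|\le u_S:=\chi_SM\phi_S$.

Take the principal intervals of $\phi_S$ in $S$, and let $G=\pi\hat L$. Then
$$
\psi_{S,J}=\av{\phi_S}_{\hat L}\,\chi_G+r_{S,J},\qquad r_{S,J}=0\text{ on }\hat L,\qquad|r_{S,J}|\le3u_S .
$$
To the first terms apply Lemma \ref{para} with $\nu=(S,G)$ and $a_\nu=2\av{|\phi_S|}_G$. By \eqref{princ} they contribute $O(\fT\|h_{\cS}\|_p\|g\|_{q'})$, and $\|h_{\cS}\|_p\le1$.

For the second terms put $b_{S,J}=|J|\int\kappa_L^2|r_{S,J}|\,d\sigma$, as in \eqref{err}. Let $x\in J$. Then $\kappa_L(y)\le|x-y|^{-1}$, and $|x-y|\ge|J|$ for $y\notin\hat L$. Since $W_L\le2W_S$, the Cauchy--Schwarz inequality gives
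$$
b_{S,J}^2\le18\,W_S\int_{|x-y|\ge|J|}\frac{|J|^2}{|x-y|^2}\,\frac{u_S(y)^2}{\rho(y)}\,d\sigma(y).
$$
Summing a geometric series, we get $\sum_{J\ni x}b_{S,J}^2\lesssim W_S\int u_S^2\rho^{-1}d\sigma$. Each $J$ occurs with at most $8$ intervals $S$. So by Lemma \ref{imb} and \eqref{wt} the $r_{S,J}$ contribute $O(\cA_0\|g\|_{q'})$.

\subsection{Far blocks}
It remains to treat $f^Q$. Take the principal intervals of $\Phi$ in $I_0$, write $\alpha_F=\av\Phi_F$ for them, and let $F=\pi Q$. Then
\begin{equation}\label{far}
f^Q=\av f_Q\chi_F+r_F-\sum_{j:\ Q\subseteq S_j\subsetneq F}r'_{S_j},
\end{equation}
where
$$
r_F=f^Q\chi_{I_0\setminus F},\qquad r'_{S_j}=\sum_{S_j\subseteq I\subsetneq S_{j-1}\cap F}d_I\chi_{F\setminus I}.
$$
Since $|\av f_Q|\le2\alpha_F$, Lemma \ref{para} and \eqref{princ} show that the first term contributes $O(\fT\|M\Phi\|_p\|g\|_{q'})$, and $\|M\Phi\|_p\lesssim1$.

The function $r_F$ vanishes on $F$. For $K\supseteq F$ we have $\av\Phi_{\hat K}\le\alpha_F$, and $\rho\ge\av\Phi_{\hat K}^\theta$ on $\hat K$. Hence
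\begin{equation}\label{cF}
|r_F|\le\beta_F\,\rho,\qquad\beta_F=\alpha_F^{1-\theta}.
\end{equation}

For a successor $S$ of $S^+$ put $m_S=\max\{|\av f_I-\av f_S|:S\subseteq I\subseteq S^+\}$. Then $m_S\le2M\phi_{S^+}$ on $S$. Let $S=S_j$ be one of the intervals in \eqref{far}, so that $\pi S=F$. The function $r'_S$ vanishes on $S$ and outside $F$. Its defining sum telescopes at every point, so $|r'_S|\le m_S$. Since $\rho\ge\alpha_F^\theta$ on $F$,
\begin{equation}\label{cS}
|r'_S|\le\beta'_S\,\rho,\qquad\beta'_S=m_S\,\alpha_{\pi S}^{-\theta}.
\end{equation}

We treat the two kinds of remainders separately, by the same argument. A remainder $r$ of either kind vanishes on an interval $R\supseteq Q$ and satisfies $|r|\le\beta\rho$, where $\beta=\beta(R)$ does not depend on $J$. Let $i\le n-7$ be the level of $R$. Let $L$ now denote the child of $R$ containing $J$, and $L'$ the child of $L$ containing $J$. Then $S_n\subseteq L'$, and the levels of $L$ and $L'$ are at most $i+2$. Therefore
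\begin{equation}\label{gap}
\max(W_L,W_{L'})\le2W_{S_{i+2}}\le2^{3+i-n}W_{S_n}.
\end{equation}
Outside $L$ we have $\kappa_{S_n}\le\frac52\kappa_{L'}$. Consequently
$$
W_{S_n}\le\frac{25}4W_{L'}+\frac1{|S_n|^2}\int_L\rho\,d\sigma\le\frac12W_{S_n}+\frac1{|S_n|^2}\int_L\rho\,d\sigma .
$$
So the large value of $W_{S_n}$ must come from mass inside $L$:
\begin{equation}\label{inside}
|S_n|^2W_{S_n}\le2\int_L\rho\,d\sigma .
\end{equation}

By \eqref{err}, $|\av{Tr,\Delta_Jg}|\lesssim\beta|J|W_L\|\Delta_Jg\|_1$. Put
$$
b_{L,J}=2^{(n-i)/4}\beta|J|W_L,\qquad u_L=\beta\rho\chi_L ,
$$
with $b_{L,J}=0$ for the pairs that do not occur. By \eqref{gap} and \eqref{inside},
$$
b_{L,J}^2\le16\cdot2^{-(n-i)/2}\,\frac{|J|^2}{|S_n|^2}\,W_L\int u_L^2\rho^{-1}d\sigma .
$$
The intervals $J\ni x$ of a given level $n$ lie in the same $S_n$. Summing first over them and then over $n$, we obtain the hypothesis of Lemma \ref{imb}.

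For a fixed $J$, the intervals $R$ of one kind have different levels $i$. Hence $\sum_R\beta|J|W_L\lesssim(\sum_Lb_{L,J}^2)^{1/2}$. By Lemma \ref{imb}, the remainders of one kind contribute
$$
O\bigl(\cA_0[u]\,\|g\|_{q'}\bigr),\qquad u^2=\rho^2\sum_R\beta(R)^2\chi_R .
$$
It remains to check that $[u]\lesssim1$ in both cases.

In the case \eqref{cF}, $u^2=\rho^2\sum_F\alpha_F^{2-2\theta}\chi_F\lesssim(M\Phi)^2$ by \eqref{princ}, and we use \eqref{wt}.

In the case \eqref{cS}, the successors of one interval are disjoint, so $\sum_Sm_S^2\chi_S\le4h_{\cS}^2$. For $p\ge2$ this is all we need. Let $p<2$. By \eqref{princ} we have $M\Phi\le\max(2\alpha_{\pi S},M(\Phi\chi_S))$ on $S$. Since $\theta<1$ and $M$ is of weak type $(1,1)$, Kolmogorov's inequality gives $\av\rho_S\lesssim\alpha_{\pi S}^\theta$. Then, by Jensen's inequality,
$$
\alpha_{\pi S}^{-2\theta}\int_S\rho\,d\sigma\lesssim\frac{\sigma(S)}{\av\rho_S}\le\int_S\rho^{-1}d\sigma .
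$$
Thus $[u]^2\lesssim\int\sum_Sm_S^2\chi_S\,\rho^{-1}d\sigma\le4[h_{\cS}]^2\le4$.

Every term of \eqref{dec} has now been estimated. This proves \eqref{main}, and with it Theorems \ref{t1} and \ref{t2}.

\section{The Lipschitz condition is sharp. The proof of Theorem \ref{t3}}

Let $B$ be the open unit ball of $\R^n$. A \emph{system} consists of
\begin{itemize}
\item finite measures $\sigma,\omega$ on the first coordinate axis, compactly supported in $B$, with $\omega(B)=1$;
\item a continuous kernel $k$, compactly supported in $B\times B$;
\item a Lipschitz function $g$, compactly supported in $B$, with $\int g\,d\omega=0$ and $\int g^2d\omega=1$.
\end{itemize}
Let $\mathfrak t$ be the best constant in $\|T\chi_I\|_{L^2(\omega)}\le\mathfrak t\,\sigma(I)^{1/2}$ and in its dual, over all intervals $I$ of the axis. A cube meets the axis in an interval. Call the system \emph{admissible} if $\mathfrak t<2$ and the best constants in (1) and (2) of Theorem \ref{t3} are strictly less than $1$.

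These quantities, and also $\|T^*g\|_{L^2(\sigma)}$, are invariant under the following operation. Translate along the axis, dilate by $\ell$, multiply the kernel by $\ell^{-n}$, multiply the measures by two constants with product $\ell^{2n}$, and renormalize $g$. We call the result a \emph{copy} of the system.

There is an admissible system with $\sigma=0$ and $k=0$. So it suffices to construct, from any admissible system, another one in which $\|T^*g\|^2$ is larger by at least $1/2$.

\subsection{The construction}
We take a small $\lambda>0$ and then let $\tau\to0$, $\tau\le1/16$. The symbol $o(1)$ refers to this limit. Put
$$
N=\lceil\lambda^{-3}\Omega(\tau)^{-2}\rceil,\qquad\eta=N\tau^{2n}\sigma(B)/\lambda .
$$
By the assumptions on $\Omega$, we have $N\to\infty$ and $\eta=o(1)$.

Let $E\subset[0,1]$ be the Cantor set obtained by keeping the two outer quarters at each step, and let $\mu$ be its natural probability measure. Below, $K$ runs over the intervals of generations $j=0,\dots,N-1$ of this construction. Such an interval has length $\ell_j=4^{-j}$, and $\mu(K)=2^{-j}$.

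Let $B_K$ be the ball of radius $\tau\ell_j$ centered at $c_K$. In $B_K$ place a copy $(\sigma_K,\omega_K,k_K,g_K)$ of the given system, with
$$
\omega_K(B_K)=w_j:=\lambda2^j\ell_j^{2n},\qquad\text{and hence}\quad\sigma_K(B_K)=2^{-j}\eta/N .
$$
All the copies lying in $K$ have total $\sigma$-mass at most $\eta\mu(K)$.

Fix a smooth $\zeta$ with $0\le\zeta\le1$, equal to $1$ for $\frac14\le|y|\le\frac12$, and equal to $0$ for $|y|\le\frac18$ and for $|y|\ge1$. Let $\zeta_K(y)=\zeta((y-c_K)/\ell_j)$. The new system is
\begin{gather*}
\tilde\sigma=\mu+\sum_K\sigma_K,\qquad\tilde\omega=\sum_K\omega_K,\qquad\tilde g=\sum_K(2^jN)^{-1/2}g_K,\\
\tilde k=\sum_Kk_K+k',\qquad k'(x,y)=\sum_K(2^j/N)^{1/2}g_K(x)\zeta_K(y).
\end{gather*}
A final rescaling puts it into $B$ and makes $\tilde\omega$ a probability measure. Note that $\zeta_K=1$ on $E\cap K$, and $\zeta_K=0$ $\tilde\sigma$-almost everywhere outside $K$.

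\subsection{The norm}
The function $\tilde g$ has mean $0$ and norm $1$, and
$$
\tilde T^*\tilde g=\frac1N\sum_K\zeta_K+\sum_K(2^jN)^{-1/2}T_K^*g_K .
$$
The first sum equals $1$ on $E$, and lies between $0$ and $1$ on the copies, whose total mass is at most $\eta$. The second sum vanishes on $E$ and has norm $\|T^*g\|$. Hence $\|\tilde T^*\tilde g\|^2\ge1+\|T^*g\|^2-o(1)$.

\subsection{The kernel}
The balls $B_K$ are disjoint, so $\sum k_K$ satisfies (1) with the same constants as $k$.

Put $\e=(\lambda N)^{-1/2}\le\lambda\Omega(\tau)$. The $K$-th term of $k'$ equals $\e\ell_j^{-n}g\bigl(\frac{x-c_K}{\tau\ell_j}\bigr)\zeta_K(y)$, and $|x-y|\asymp\ell_j$ on its support. So $|k'|\le C_g\e|x-y|^{-n}$. Each difference in (1) involves at most two terms of $k'$. With $s=|x-x'|/|x-y|$, it is at most
$$
C_g\,\e\min(1,s/\tau)\,|x-y|^{-n}\le C_g\,\lambda\,\Omega(s)\,|x-y|^{-n},
$$
by the concavity of $\Omega$. Finally, $\int|k'|\,dy\le C_g\e$ and $\int|k'|\,dx\le C_g\e N\tau^n$. By Schur's test the norm of $k'$ on $L^2(\R^n)$ is at most $C_g(\tau^n/\lambda)^{1/2}=o(1)$. So the constants in (1) grow by at most $C_g\lambda+o(1)$.

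\subsection{The Muckenhoupt condition}
Let $z=(s,t)$, let $x_0$ be the point of $E$ nearest to $z$, and let $d=|z-x_0|\ge t$. Summing the masses of the copies, we find that for all $r>0$
$$
\tilde\sigma(B(x_0,r))\lesssim r^{1/2},\qquad\tilde\omega(B(x_0,r))\lesssim\lambda r^{2n-1/2}.
$$
At most one $K$ satisfies $|z-c_K|<\ell_j/8$. Remove its copy, if there is one, and call the remaining measures $\sigma'$ and $\omega'$. On their supports $|z-y|\gtrsim d+|y-x_0|$. Hence
$$
\cP\sigma'(z)\lesssim t^nd^{1/2-2n},\qquad\cP\omega'(z)\lesssim\lambda t^nd^{-1/2},
$$
and the product is $\lesssim\lambda$.

If a copy was removed, then $d\asymp\ell_j$, $\cP\sigma_K\le2^{-j}t^{-n}$ and $\cP\omega_K\le w_jt^{-n}$. So both mixed products are also $\lesssim\lambda$. The product $\cP\sigma_K\cdot\cP\omega_K$ obeys the old bound. Thus the constant in (2) grows by $O(\lambda)$.

\subsection{The testing conditions}
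Let $I$ be an interval. We have
$$
\tilde T^*\chi_I=\sum_KT_K^*\chi_I+\sum_K(2^j/N)^{1/2}\zeta_K\int_Ig_K\,d\omega_K .
$$
The first sum has norm at most $\mathfrak t\,\tilde\omega(I)^{1/2}$. Since each $g_K$ has mean zero, the second sum has at most two nonzero terms. Each of them has norm at most $(2\tilde\omega(I)/N)^{1/2}$.

In the other direction, on $B_K$ we have $\tilde T\chi_I=T_K\chi_I+v_K$, where
$$
\|T_K\chi_I\|^2\le\mathfrak t^2\sigma_K(I),\qquad\|v_K\|^2\le\frac{2^j}N\,\tilde\sigma(I\cap K)^2 .
$$
Let $U$ be the union of those $K$ that are contained in $I$. Summing over these $K$,
$$
\sum\sigma_K(I)\le\eta\,\tilde\sigma(U),\qquad\sum\|v_K\|^2\le(1+\eta)\,\tilde\sigma(U).
$$
For the other $K$ we have $\sum\sigma_K(I)\le\tilde\sigma(I\setminus U)$. At most two of them in each generation meet $I$, so for them
$$
\sum\|v_K\|^2\le\frac2N\sum_j2^j\min(\tilde\sigma(I),2^{1-j})^2\lesssim\frac{\tilde\sigma(I)}N .
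$$
Altogether,
$$
\|\tilde T\chi_I\|^2\le\tilde\sigma(U)+\mathfrak t^2\tilde\sigma(I\setminus U)+o(1)\,\tilde\sigma(I).
$$
So the new testing constant is at most $\max(1,\mathfrak t)+o(1)<2$.

If first $\lambda$ and then $\tau$ are small enough, the new system is admissible and $\|T^*g\|^2$ has grown by at least $1/2$. Theorem \ref{t3} is proved.

\section{Concluding remarks}

1) Haar multipliers are the degenerate case of our argument. For them one can expand on the ordinary dyadic tree, and $\av{Tr,\Delta_Jg}=0$ whenever $r$ vanishes on $J$. Then $\Sigma_3$ is just the paraproduct of Lemma \ref{para}, and $\Sigma_2$ involves only pairs of siblings. The tails in \eqref{muck} are not needed, and we are back in the known situation of \cite{NTV1} and \cite{V}.

\medskip

2) The kernels in Theorem \ref{t3} are finite sums of rank one terms, and the proof gives (3) for every subsum. The truncation at distance $r$ differs from a subsum by a kernel of size $O(r^{-n})$ supported where $|x-y|\lesssim r$. By (2) such a kernel has norm $O(1)$. So testing all the truncations does not save the theorem.

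\medskip

3) We do not settle the case of smooth kernels in $\R^n$, $n\ge2$, and in particular that of the Riesz transforms. Theorem \ref{t3} shows that a testing theorem for them cannot follow from the standard size and first order smoothness estimates alone.

\end{document}
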